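\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Main}[Thm]{Main Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}
\newcommand{\B}[1]{\mathbb{#1}}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\bo}{\mathbf}
\newcommand{\wt}{\widetilde}
\newcommand{\Gm}{\Gamma}
\newcommand{\gm}{\gamma}
\newcommand{\Dt}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\bs}{\backslash}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

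\title[Hecke symmetry in characteristic $p$]{On the arithmeticity of varieties\\ with Hecke symmetry in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider towers of smooth projective varieties over $\overline{\B F}_p$ with an action of a semisimple $\ell$-adic group of rank at least two. No lift to characteristic zero, no $p$-divisible group and no modular interpretation is assumed. We show that every irreducible tower of this kind is arithmetic. It determines a totally real field $F$ and a totally definite group $\bo I$ over $F$. It has a non-empty supersingular locus, uniformized by a subgroup of $\bo I(F)$, and it carries Hecke-equivariant level structures for $\bo I$ at all places prime to $p$, which form an $F$-rational compatible system. In the appendix we use discriminants of intersection forms to compare the actions of a correspondence on different members of a compatible system.
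\end{abstract}
\maketitle

\section{Introduction}

A Shimura variety comes in a tower of \'etale covers, and a large totally disconnected group acts on this tower. Over the complex numbers such a symmetry is very restrictive. For curves, Margulis' commensurator theorem shows that it occurs only for Shimura curves (see \cite{Mo}). In any dimension, Varshavsky \cite{Va}, building on work of Kazhdan, characterized Shimura varieties by their Hecke symmetry together with an equivariant flat torsor. His proof has two halves. The first identifies the universal cover with a symmetric domain. The second recovers the arithmetic, that is, a totally real field and a group over it, from the lattice acting on this domain.

In characteristic $p$ there is neither a domain nor a visible lattice. The question whether Hecke symmetry still has an arithmetic origin goes back to Ihara's work on curves \cite{Ih}, and it was raised for \'etale correspondences of curves by Krishnamoorthy \cite{Kr}. He showed that a correspondence without a core has at most one finite \'etale orbit, the analogue of the supersingular locus. For the reduction of a Shimura variety of PEL type, the supersingular locus is uniformized by a definite group \cite{RZ}, and the local systems at different primes are compatible. These facts are proved with abelian varieties. For Shimura varieties with no known modular interpretation, compatibility was obtained by Klevdal and Patrikis \cite{KP}, who use the lattice and the special points in characteristic zero.

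The goal of this paper is to show that all these structures are forced by Hecke symmetry alone, in any dimension, and that symmetry at a single prime is enough. For example, let $X$ be any connected tower of smooth projective varieties over $\overline{\B F}_p$ with an action of $G=PSL_3(\B Q_\ell)$. Our Main Theorem (see Section 4) asserts that $X$ has points with finite Hecke orbit, and that their stabilizers are arithmetic subgroups of a single totally definite group $\bo I$ over a totally real field $F$. It also asserts that the traces of Frobenius in the adjoint representation generate precisely $F$, and that $X$ has equivariant level structures with values in $\bo I(F_w)$ for all $w\nmid p$, with compatible Frobenius elements. This is the counterpart in characteristic $p$ of Margulis' arithmeticity theorem and of the second half of \cite{Va}.

The proof runs as follows. The tower descends to a finite field, so its adjoint local system has companions, and every point has a Newton polygon. On a smallest closed $G$-stable subset this polygon is constant, which forces the monodromy there to be finite. This produces a lattice $\Gm\subset G$, and Margulis' theorem gives $F$ and $\bo I$. To see that all the lattices obtained in this way belong to one group, we prove that the locus where the Newton polygon jumps is connected modulo $G$. Here we combine a theorem of de Jong and Oort with the Hodge index theorem.

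It remains to relate $F$ to Frobenius. The group $\Gm$ acts on a fibre of each companion. By superrigidity this action is either finite or given by an embedding of $F$ into the field of coefficients. The difficulty is that elements of $\Gm$ are not Frobenius elements, so a priori the answer depends on the companion. We realize the trace of an element of $\Gm$ as an intersection number on an auxiliary surface. The discriminant of the intersection form is determined by Frobenius elements up to squares, and this turns out to be enough.

Passing to a supersingular point of a Hecke-stable subvariety is an idea of Chai \cite{Ch}, and the combination of companions with superrigidity is taken from \cite{KP}. The appendix uses the method of moments of Larsen and Katz \cite{Ka}.

In the second section we recall the results on lattices and companions which we need, and prove two lemmas on Newton polygons. In the third section we attach a compatible system to a tower. The fourth section contains the Main Theorem and its consequences, and the fifth contains its proof. The argument with discriminants is given in the appendix.

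We stress what is not proved. We do not construct a morphism from $X$ to a Shimura variety, nor Hecke correspondences at the new places. The first half of \cite{Va} has no literal analogue here, because proper subvarieties of a Shimura variety modulo $p$ can have the same symmetry.

\medskip
\centerline{\bf Notation and conventions}

1) We put $k=\overline{\B F}_p$. Varieties are over $k$ unless a finite ground field is specified, and we enlarge finite ground fields when necessary. Points are closed points.

2) The letter $\ell$ denotes a prime different from $p$. For a number field $E$, the letter $\la$ denotes a finite place of $E$ not above $p$.

3) For a field $L$ we write $L^{\square}$ for the set of squares in $L$, including $0$.

4) $W^\nu$ is the normalization of $W$, and $\Fr_y$ is the Frobenius element at a point $y$.

\section{Preliminaries}

\begin{Emp}\label{E:groups}
Let $S$ be a non-empty finite set. For $v\in S$ let $K_v$ be a finite extension of $\B Q_{\ell_v}$, where $\ell_v\neq p$, and let $\bo G_v$ be an isotropic, adjoint, absolutely simple group over $K_v$. Let $G_v=\bo G_v(K_v)^+$ be the subgroup generated by the unipotent elements. It is open, of finite index, compactly generated and simple as an abstract group \cite[Ch.~I]{Ma}. Put $G=\prod_{v\in S}G_v$. The {\em rank} of $G$ is the sum of the $K_v$-ranks of the $\bo G_v$. The normalizer of a compact open subgroup of $G$ is compact. The group of continuous outer automorphisms of $G$ is finite, as one sees on Lie algebras.
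\end{Emp}

\begin{Emp}\label{E:Mar}
A cocompact lattice $\Gm\subset G$ is finitely generated and has trivial centralizer, so its normalizer is discrete. Suppose that $G$ has rank at least two and that $\Gm$ projects injectively to each $G_v$. Then Margulis' theorems \cite[Ch.~VIII, IX]{Ma} give the following.

i) There are a totally real field $F$, an adjoint absolutely simple group $\bo I$ over $F$ which is compact at all real places, an identification of $S$ with a set of finite places of $F$, and isomorphisms $(F_v,\bo I_{F_v})\cong(K_v,\bo G_v)$, for which $\Gm$ is an $S$-arithmetic subgroup of $\bo I(F)$. The commensurator of $\Gm$ in $\prod_v\bo G_v(K_v)$ is $\bo I(F)$. These data depend only on the commensurability class of $\Gm$.

ii) Let $\Gm'\subset\Gm$ have finite index, and let $L$ be a field of characteristic zero. The Zariski closure of the image of any linear representation of $\Gm'$ over $L$ has semisimple identity component. In particular, $\Gm'$ has finite abelianization. Every Zariski dense homomorphism from $\Gm'$ to an adjoint absolutely simple $L$-group $\bo H$ is induced by an embedding $F\to L$ and an isomorphism $\bo I_L\cong\bo H$.

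It follows from ii) that, when $\dim\bo H=\dim\bo I$, every homomorphism $\Gm'\to\bo H(L)$ with infinite image is Zariski dense.
\end{Emp}

The next result is due to Lafforgue, Deligne, Drinfeld, Abe and Kedlaya. See \cite[Thm.~0.1.1]{Ke2}, which is also the source of the last assertion in dimension greater than one.

\begin{Thm}\label{T:comp}
Let $B$ be a smooth geometrically connected variety over $\B F_q$, and let $V$ be an irreducible lisse $\overline{\B Q}_\ell$-sheaf on $B$ with determinant of finite order. Then the coefficients of the characteristic polynomials of Frobenius generate a number field $E$. Their roots are units away from $p$, and all their complex absolute values are $1$. For every $\la$ there is an irreducible lisse $\overline{E_\la}$-sheaf with the same characteristic polynomials (a {\em companion}). For every place of $E$ above $p$ there is an irreducible overconvergent $F$-isocrystal with this property.
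\end{Thm}

\begin{Emp}\label{E:adj}
Suppose that $V$ is the adjoint sheaf of a homomorphism, with open image, from $\pi_1(B)$ to an adjoint absolutely simple group over an $\ell$-adic field. The group of components of the monodromy group, and its identity component with the tautological representation, are the same for all companions \cite{Chin,DA}. A compact Zariski dense subgroup of an adjoint absolutely simple group over an $\ell$-adic field is open in a form of that group over the closed subfield generated by the adjoint traces \cite[\S0]{Pi}.

Hence for each $\la$ there are an adjoint absolutely simple group $\bo H_\la$ over $E_\la$, of the same type, and a homomorphism $\rho_\la:\pi_1(B)\to\bo H_\la(E_\la)$ with open image, whose adjoint sheaf $V_\la$ is a companion of $V$. The image of the geometric fundamental group is also open, being normal with abelian quotient. We equip $V_\la$ with the Killing form and call $(V_\la)_\la$ an {\em adjoint system}.
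\end{Emp}

\begin{Emp}\label{E:Newton}
Let $B$ be projective, and let $V_v$, $v\in S$, be sheaves as in Theorem \ref{T:comp}. Let $\C E$ be the direct sum of the $F$-isocrystals underlying all their companions at places above $p$, and let $N(y)$ be the Newton polygon of $\C E$ at $y$. Its slopes are the $p$-adic valuations of the eigenvalues of $\Fr_y$ on the $V_v$, normalized by the degree of $y$ and taken with fixed positive multiplicities. We write $N(y)=0$ if all slopes vanish.

We use the following standard facts (see \cite[\S\S3--4]{Ke1}). The function $N$ takes finitely many values, and the polygon rises under specialization, with fixed endpoints. On a smooth connected variety mapping to $B$, the {\em jump locus}, where $N$ differs from its generic value, is empty or of pure codimension one. A convergent $F$-isocrystal with constant Newton polygon has a slope filtration.

In the next two lemmas $W$ is a smooth connected projective variety with a morphism to $B$.
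\end{Emp}

\begin{Lem}\label{L:const}
If $N$ is constant on $W$, then each $V_v$, and each of its $\la$-adic companions, has finite geometric monodromy on $W$.
\end{Lem}
\begin{proof}
(Compare \cite{Ko,Ts}.) By the Lefschetz theorem we may assume that $W$ is a curve, defined over a finite field. Let $\C L$ be an irreducible constituent of the pull-back of one of these sheaves. For each $p$-adic valuation of $\overline{\B Q}$ its Newton polygon is semicontinuous, by Theorem \ref{T:comp}. The sum of the squares of the slopes is additive, and it strictly decreases when a polygon rises. So the constancy of $N$ implies that of all the polygons of $\C L$.

Twist $\C L$ by a constant sheaf so that its determinant has finite order. Its $p$-adic companions are irreducible, also as convergent $F$-isocrystals because $W$ is proper. By the slope filtration they have the single slope $0$. Thus the eigenvalues of Frobenius on $\C L$ are roots of unity, by Kronecker's theorem. Their degrees over $\B Q_\ell$ are bounded, hence so are their orders. By the theorems of Chebotarev and Burnside, $\C L$ has finite monodromy. Finally, pure sheaves are geometrically semisimple \cite[3.4.1]{De}.
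\end{proof}

\begin{Lem}\label{L:fun}
Suppose that the jump locus of $W$ is a disjoint union of non-empty closed subsets $D'$ and $D''$. Then there is a non-constant rational function on $W$ whose zeros lie in $D'$ and whose poles lie in $D''$.
\end{Lem}
\begin{proof}
Numerically trivial line bundles over $k$ are torsion. This settles the case of curves.

a) Let $W$ be a surface. We claim that the intersection form on a connected component $D_0$ of the jump locus is not negative definite. The argument is that of \cite[\S4]{dJO}.

Choose $y\in D_0$. Some vertex $(a,b)$ of the generic polygon lies strictly below $N(y)$. Let $\C F$ be $\bigwedge^a\C E$ with its Frobenius divided by $p^b$. Off the jump locus $\C F$ has a unit-root subobject of rank one, given by a character $\chi$ with values in $\B Z_p^\times$. At $y$ all slopes of $\C F$ are positive.

If $D_0$ is negative definite, it contracts to a normal point \cite[Thm.~2.9]{Ar}. Let $A$ be the complete local ring of this point, $T\to\Spec A$ the induced resolution, and $T^\circ$ the punctured spectrum. By \cite[Thm.~3.2]{dJO}, the map $H^1_{et}(T,\B Q_p)\to H^1_{et}(T^\circ,\B Q_p)$ is an isomorphism. Hence a power of $\chi|_{T^\circ}$ extends to $T$. So there is an arc $\Spec k[[t]]\to W$ through $y$, not contained in $D_0$, on whose generic point $\chi$ is trivial. This gives a non-zero map from the unit $F$-isocrystal to $\C F$ over $k((t))$. Such a map extends over $k[[t]]$ by \cite[Thm.~1.1]{dJ}. Being horizontal, it is non-zero at $y$. Thus $\C F$ has a slope $0$ at $y$, a contradiction.

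b) Let $d=\dim W\geq2$, and let $H$ be very ample. Apply a) to a general surface section. By Bertini's theorem we get a non-zero divisor $A'$ supported on $D'$ with $A'^2H^{d-2}\geq0$. Replacing it by its positive or negative part, we may take it effective. Choose $A''$ on $D''$ in the same way, and scale so that $(A'-A'')H^{d-1}=0$. The supports are disjoint, so $(A'-A'')^2H^{d-2}\geq0$. By the Hodge index theorem $A'-A''$ is numerically trivial, and a multiple of it is principal.
\end{proof}

\section{Basic construction}

\begin{Def}\label{D:tower}
A {\em $G$-tower} is a $k$-scheme $X$ with an action of $G$, which has the following property for some compact open subgroup $U\subset G$. For each open normal subgroup $U'\subset U$ the quotient $X_{U'}=U'\bs X$ is a connected smooth projective variety, the map $X_{U'}\to X_U$ is an \'etale Galois cover with group $U/U'$, and $X=\varprojlim X_{U'}$.

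We write $\Gm_x\subset G$ for the stabilizer of a point $x\in X$. It is discrete. The tower is {\em irreducible} if each $\Gm_x$ projects injectively to each $G_v$. A point $x$ is {\em basic} if its Hecke orbit, that is, the image of $Gx$ in $X_U$, is finite.
\end{Def}

Irreducibility is the analogue of property f${}_3$) of \cite{Va}. It is automatic when $S$ has one element. We fix $U$ and assume, after shrinking it, that it is torsion-free.

\begin{Ex}
Take a projective Shimura variety of abelian type for an adjoint group, with hyperspecial level at $p$, and with infinite level at a finite set of isotropic places prime to $p$. The connected components of its geometric special fibre are $G$-towers. The closed Newton strata of positive dimension in the varieties of \cite{HT} lead to further examples.
\end{Ex}

\begin{Emp}
Let $\wt X\to X$ be the universal pro-finite \'etale cover, and put $\pi=\Aut(\wt X/X_U)=\pi_1(X_U)$. Let $\Pi$ be the group of all lifts to $\wt X$ of elements of $G$. It is locally compact, $\pi$ is a compact open subgroup, and we have an exact sequence
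$$1\to\Pi_0\to\Pi\to G\to1$$
with $\Pi_0\subset\pi$. If $\wt x\in\wt X$ lies over $x$, then its stabilizer $\Pi_{\wt x}$ maps isomorphically onto $\Gm_x$.
\end{Emp}

\begin{Lem}\label{L:desc}
The tower, together with the action of $G$, descends to a finite field $\B F_q$.
\end{Lem}
\begin{proof}
Let $g_1,\dots,g_r$ generate $G$ together with $U$, and put $U_i=U\cap g_i^{-1}Ug_i$. There are two maps $X_{U_i}\to X_U$, the projection and the map induced by $g_i$. Choose a point $\wt x\in\wt X$. Choose also models of these varieties and maps over a finite field, for which the images of $\wt x$ are rational.

Let $\varphi$ be the lift to $\wt X$ of the semilinear Frobenius automorphism of $X_U$ which fixes $\wt x$. It normalizes $\pi$, and it induces the Frobenius on each $X_{U_i}$. Hence $\varphi\wt g_i\varphi^{-1}\in\pi\wt g_i$ for a lift $\wt g_i$ of $g_i$. So $\varphi$ normalizes $\Pi$, and also $\Pi_0$, which is its largest compact normal subgroup. Thus $\varphi$ acts on $X$, and it induces a continuous automorphism of $G$ preserving $U$. By \ref{E:groups}, a power of this automorphism is conjugation by an element of $U$. Replace $\varphi$ by this power and correct it by an element of $\pi$. It then commutes with $G$, and gives the required descent datum on all the $X_{U'}$.
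\end{proof}

\begin{Emp}\label{E:sheaves}
We fix such a model, and write $\varphi$ for its Frobenius, which acts on $X$ and commutes with $G$. The $U$-torsor $X\to X_U$ and the representation $\Lie\bo G_v$ define a lisse $K_v$-sheaf $V_v$ on $X_U$ over $\B F_q$, to which \ref{E:adj} applies. If $\varphi^nx=\kappa x$ with $\kappa\in U$, then the corresponding Frobenius element acts on $V_v$ by $\Ad\kappa_v^{\pm1}$.

Define $N$ as in \ref{E:Newton}, and regard it as a function on $X$. It is $G$-invariant. Indeed, given $g\in G$, we can replace $n$ by a multiple so that $g\kappa g^{-1}\in U$, and then $\varphi^n(gx)=(g\kappa g^{-1})gx$.

Fix $v_0\in S$, and put $m=\dim\bo G_{v_0}$. Let $E\subset K_{v_0}$, $\bo H_\la$, $\rho_\la$ and $V_\la$ be attached to $V_{v_0}$ as in \ref{E:adj}. The field $E$ is dense in $K_{v_0}$. At the corresponding place $\la_0$ we take $\bo H_{\la_0}=\bo G_{v_0}$ and $V_{\la_0}=V_{v_0}$.
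\end{Emp}

\begin{Prop}\label{P:ext}
Each $\rho_\la|_\pi$ extends uniquely to a continuous homomorphism $\rho_\la:\Pi\to\bo H_\la(E_\la)$.
\end{Prop}
\begin{proof}
Let $\wt g\in\Pi$ lift $g\in G$. The two pull-backs of $V_{v_0}$ to $X_{U\cap g^{-1}Ug}$ are isomorphic over $\B F_q$. So the two pull-backs of $V_\la$ have the same traces of Frobenius. They are absolutely irreducible, hence isomorphic. An isomorphism normalizes the Zariski closure $\Ad\bo H_\la$ of the monodromy. It therefore defines an automorphism $\rho_\la(\wt g)$ of $\bo H_\la$ which sends $\rho_\la(\sigma)$ to $\rho_\la(\wt g\sigma\wt g^{-1})$ for all $\sigma$ in an open subgroup of $\pi$. By Zariski density this property determines $\rho_\la(\wt g)$. So we get a homomorphism $\Pi\to\Aut(\bo H_\la)(E_\la)$ extending $\rho_\la|_\pi$. The induced map to the finite group of outer automorphisms factors through $G$, hence is trivial.
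\end{proof}

\section{Main Theorem and its applications}

\begin{Main}\label{T:Main}
Let $X$ be a $G$-tower over $\overline{\B F}_p$, and let $Z\subset X$ be the set of basic points.

a) The set $Z$ is closed, and it meets every non-empty closed $G$-stable subset of $X$. It is not a disjoint union of two non-empty closed $G$-stable subsets. A point of $X$ is basic if and only if it is fixed by a power of $\varphi$.

Suppose that $X$ is irreducible and that $G$ has rank at least two. Then there are a totally real field $F$, an adjoint absolutely simple group $\bo I$ over $F$ which is compact at all real places, an identification of $S$ with a set of finite places of $F$, and isomorphisms $(F_v,\bo I_{F_v})\cong(K_v,\bo G_v)$, with the following properties.

b) There is a connected union $M\subset Z$ of projective varieties, with stabilizer $\Dt\subset G$, such that
$$Z=[G\times M]/\Dt.$$
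The group $\Dt$ is contained in $\bo I(F)$, and it is bounded at every finite place $w\notin S$ prime to $p$. For $x\in M$ the group $\Gm_x$ is an $S$-arithmetic subgroup of $\bo I(F)$.

c) Fix $\wt x\in\wt X$ over $x\in M$. For every finite place $w\nmid p$ of $F$ there is a continuous homomorphism $\rho_w:\Pi\to\bo I(F_w)$ with open image, whose restriction to $\Pi_{\wt x}\cong\Gm_x$ is the natural inclusion. For $w\in S$ it is the projection to $G_w$, and for $w\notin S$ its image is compact.

d) The adjoint sheaves of the $\rho_w$ descend to the model of $X_U$ over $\B F_q$. Their characteristic polynomials of Frobenius have coefficients in $F$ and do not depend on $w$. These coefficients generate $F$.
\end{Main}

\begin{Rem}
By b), the pair $(F,\bo I)$ is unique up to isomorphism. For a Shimura variety of PEL type, $\bo I$ is the adjoint group of self-isogenies of a basic abelian variety, and b) is the uniformization of \cite{RZ} on the level of points.
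\end{Rem}

The first application says that symmetry at the places of $S$ produces level structures at all other places prime to $p$.

\begin{Cor}
Let $X$ be irreducible, let $G$ have rank at least two, and let $S'$ be a finite set of finite places of $F$, prime to $p$ and disjoint from $S$. Then there are a compact open subgroup $U'\subset\prod_{w\in S'}\bo I(F_w)$ and a connected $G$-equivariant $U'$-torsor over $X$. The stabilizer in $G\times U'$ of a suitable point over $x$ is $\Gm_x$, embedded diagonally.
\end{Cor}
\begin{proof}
Put $\rho=\prod_{w\in S'}\rho_w$ and $U'=\rho(\Pi)$. This compact group contains $\Gm_x$, so it is open by strong approximation. As $G$ has no non-trivial profinite quotient, $\rho(\Pi_0)=U'$. Hence $\Pi\to G\times U'$ is surjective, and we take the quotient of $\wt X$ by its kernel.
\end{proof}

Next we extend to all towers two phenomena found by Ihara \cite{Ih} for modular curves.

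\begin{Cor}
Let $X$ be a $G$-tower.

1) There is an $n$ such that $|X_{U'}(\B F_{q^n})|\geq[U:U']$ for all open subgroups $U'\subset U$.

2) A finite \'etale equivariant morphism of $G$-towers $X'\to X$ which has an equivariant section over $Z$ is an isomorphism.
\end{Cor}
\begin{proof}
If $\varphi^n$ fixes a basic point $x$, then it fixes all of $Ux$. This gives 1). In 2), the basic locus of $X'$ is the preimage of $Z$. The image of the section is open, closed and $G$-stable in it, so it is everything by a). Thus the morphism has degree one.
\end{proof}

Finally we recover in characteristic $p$ a basic consequence of Deligne's axioms, the existence of a compact inner form. Let $\bo G$ be an adjoint absolutely simple group over $\B Q$. Let $\Sigma$ be a finite set of primes containing $p$ and the primes at which $\bo G$ is anisotropic. Definition \ref{D:tower} makes sense for the restricted product $G^\Sigma$ of the groups $\bo G(\B Q_\ell)^+$, $\ell\notin\Sigma$.

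\begin{Cor}
Suppose that there is an irreducible $G^\Sigma$-tower over $\overline{\B F}_p$. Then $\bo G_{\B R}$ is an inner form of a compact group, and the sheaves $V_\ell$, $\ell\notin\Sigma$, descend to a $\B Q$-rational compatible system over a finite field. In particular, there is no such tower for $\bo{PGL}_n$ with $n\geq3$.
\end{Cor}
\begin{proof}
Take $U=\prod U_\ell$. Let $S$ be a finite set of at least two primes outside $\Sigma$. The quotient of the tower by $\prod_{\ell\notin S}U_\ell$ is an irreducible tower for $\prod_{\ell\in S}\bo G(\B Q_\ell)^+$. For $S\subset S'$, a basic point for $S'$ maps to a point whose stabilizer is an $S$-arithmetic subgroup of the same group $\bo I$. So $(F,\bo I)$ does not depend on $S$.

Thus $F$ has a place of degree one above almost every prime, and $F=\B Q$ by Chebotarev's theorem. The groups $\bo I$ and $\bo G$ are isomorphic over almost every $\B Q_\ell$, so the Galois actions on their Dynkin diagrams have the same kernel. All involutions of a connected diagram are conjugate, hence $\bo G_{\B R}$ is an inner form of $\bo I_{\B R}$. Fix $\ell_0\notin\Sigma$. By d), each $V_\ell$ is geometrically isomorphic to the $\ell$-adic companion of $V_{\ell_0}$, which gives the second assertion.
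\end{proof}

\section{Proof of the Main Theorem}

We call a subset of $X$ {\em stable} if it is closed, non-empty and $G$-stable. A stable set $Y$ is the preimage of a closed subset $Y_U\subset X_U$. It is {\em $G$-connected} if it is not a disjoint union of two stable sets.

\medskip
{\bf Step 1}. Existence of basic points.

I) Let $Y$ be a stable set on which $N$ is constant. Let $Y_0$ be an irreducible component of $Y$, with image $W$ in $X_U$ and with stabilizer $\Gm(Y_0)\subset G$. The components of $Y$ over $W$ correspond to the connected components of $X\times_{X_U}W^\nu$. So $\Gm(Y_0)\cap U$ is the image of $\pi_1(W^\nu)$. It is finite, by Lemma \ref{L:const} applied to a smooth projective alteration of $W$, and hence trivial. Therefore $Y_0$ is a projective variety, finite over $W$, and $\Gm(Y_0)$ is discrete. Since $U$ has finitely many orbits on the components of $Y$, the set $U\bs G/\Gm(Y_0)$ is finite. So $\Gm(Y_0)$ is a cocompact lattice.

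II) Let $W$ be defined over $\B F_{q^n}$. Then $\varphi^nY_0=\kappa Y_0$ with $\kappa\in U$. As $\varphi$ commutes with $G$, the element $\kappa$ normalizes $\Gm(Y_0)$. The normalizer is discrete and $U$ is torsion-free, so $\kappa=1$. Since $Y_0\to W$ is finite, every $x\in Y_0$ is fixed by a power of $\varphi$. The same power fixes all points of $Gx$. Hence $x$ is basic, $N(x)=0$, and the orbit $\Gm(Y_0)x$ is finite. In particular, $\Gm_x$ is a cocompact lattice commensurable with $\Gm(Y_0)$.

III) In any stable set, the points where $N$ takes a given maximal value form a stable subset. By II), these points are basic. The orbit of a basic point is stable, so $N$ vanishes on it by II). Conversely, the set $\{N=0\}$ is stable, so its points are basic and fixed by powers of $\varphi$. Finally, $N$ vanishes at any point fixed by a power of $\varphi$. This shows that $Z=\{N=0\}$, and it proves a) except for connectedness.

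\medskip
{\bf Step 2}. Connectedness.

I) Let $Y\not\subset Z$ be a stable set on whose irreducible components $G$ acts transitively. Let $D\subset Y$ be the locus where $N$ differs from its generic value. It contains $Y\cap Z$, so it is stable. We claim that $D$ is $G$-connected.

Suppose that $D=D'\sqcup D''$ with $D'$ and $D''$ stable. By transitivity, every component of $Y$ meets both. Apply Lemma \ref{L:fun} to a smooth projective alteration of each component of $Y_U^\nu$, and take norms. We get a rational function $f$ on $Y^\nu_U$ with zeros over $D'$ and poles over $D''$. Its divisor is non-zero: on the alteration the divisor of zeros moves in a pencil without base points, so it is not contracted.

II) The group $G$ acts on $Y^\nu=X\times_{X_U}Y^\nu_U$. Let $\C D$ be the finite-dimensional space of $\B Q$-Weil divisors on $Y_U^\nu$ supported over $D$. We view its elements as $U$-invariant functions on the set of prime divisors of $Y^\nu$ over $D$. Choose a compact symmetric generating set $\Xi=U\Xi U$ of $G$ containing $U$. Let $\Theta$ be the operator on $\C D$ which averages the translates by $\Xi/U$. It preserves the span of the principal divisors, as one sees by multiplying the translates of a function.

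The matrix of $\Theta$ is stochastic and rational, and its irreducible blocks correspond to the $G$-orbits of prime divisors. So the Ces\`aro limit of its powers is a polynomial in $\Theta$ with rational coefficients. This limit sends a non-zero non-negative function on a $G$-orbit to a positive constant. Applying it to the divisor of $f$, we may assume that this divisor is $G$-invariant, and still non-zero with zeros over $D'$ and poles over $D''$.

For $g\in\Xi$ the quotient $g(f)/f$ is then locally constant. Altogether these quotients take finitely many values in $k^\times$, which are roots of unity. Replacing $f$ by a power, we may assume that $f$ is $G$-invariant.

III) The zeros and the poles of $f$ are disjoint, so $f$ is a surjective morphism $Y^\nu\to\B P^1$. The function $f$ is regular over $D'$, and $1/f$ is regular over $D''$. By properness $f$ takes only finitely many values over $D$. The image in $X$ of any other fibre is a stable subset of $Y$ disjoint from $D$, and hence from $Z$. This contradicts Step 1 and proves the claim.

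IV) We now show by induction on the dimension that $Y\cap Z$ is $G$-connected whenever $G$ acts transitively on the components of the stable set $Y$. This is clear if $Y\subset Z$. Otherwise write $D=D_1\cup\dots\cup D_r$, where each $D_i$ is the union of one $G$-orbit of components of $D$. Each $D_i$ is stable, and $D_i\cap Z$ is $G$-connected by induction. If $D_i\cap D_j$ is non-empty, it meets $Z$ by Step 1. As $D$ is $G$-connected, so is $D\cap Z=Y\cap Z$. Taking $Y=X$ completes the proof of a).

\medskip
{\bf Step 3}. Construction of $F$ and $\bo I$.

From now on $X$ is irreducible and $G$ has rank at least two. Fix $x\in Z$ and $\wt x$ over it, and put $\Gm=\Gm_x\cong\Pi_{\wt x}$. Define $F$ and $\bo I$ by \ref{E:Mar}, i).

Let $M$ be the union of the irreducible components of $Z$ which can be joined to $x$ by a finite chain of components, and let $\Dt$ be its stabilizer. Both $GM$ and its complement in $Z$ are unions of $G$-orbits of components, so both are closed. Hence $Z=GM$ by a). Two translates of $M$ are equal or disjoint, so $Z=[G\times M]/\Dt$.

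By Step 1, II), the groups $\Gm_y$ with $y\in M$ are all commensurable with $\Gm$. So $\Dt$ commensurates $\Gm$, and $\Dt\subset\bo I(F)$. This proves b), except for boundedness.

\medskip
{\bf Step 4}. The action of $\Gm$ on the companions.

I) By Jordan's theorem, a finite subgroup of $GL_m$ in characteristic zero has an abelian subgroup of bounded index. The group $\Gm$ has finitely many subgroups of given index, each with finite abelianization. So some subgroup $\Gm_0\subset\Gm$ of finite index is killed by every $\rho_\la$ for which $\rho_\la(\Gm)$ is finite. By \ref{E:Mar}, for each $\la$ one of the following holds:

$(*)$ $\rho_\la$ is trivial on $\Gm_0$;

$(**)$ $\rho_\la|_{\Gm}$ is induced by an embedding $\iota_\la:F\to E_\la$ and an isomorphism $\bo I_{E_\la}\cong\bo H_\la$.

II) The group $\Gm_0$ is Zariski dense in $\mathrm{Res}_{F/\B Q}\bo I$. So we can choose $\gm\in\Gm_0$ such that $\beta=(\Tr\Ad\gm/m)^2$ generates $F$ and differs from $0$ and $1$. Put
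$$\beta_\la=(\Tr\Ad\rho_\la(\gm)/m)^2\in E_\la.$$
This is $1$ in case $(*)$ and $\iota_\la(\beta)$ in case $(**)$. So the $\beta_\la$ are roots of one non-zero polynomial over $\B Q$, and all of them are totally positive algebraic numbers.

III) Let $f_1,f_2:X_{U\cap\gm^{-1}U\gm}\to X_U$ be the projection and the map induced by $\gm$. They agree at the image $c$ of $x$. Proposition \ref{P:ext} gives isometries $f_1^*V_\la\cong f_2^*V_\la$, whose fibres at $c$ are the $\Ad\rho_\la(\gm)$. Restrict everything to a smooth complete intersection curve through $c$. We get a loop in the sense of Definition \ref{D:loop}, with invariants $\beta_\la$.

By Theorem \ref{T:loop} there is a $b\in E$, equal to $\beta_\la$ for some $\la$, such that every $\beta_\la/b$ is a root of unity. These quotients are totally positive, so $\beta_\la=b$ for all $\la$. At $\la_0$ this says that $\beta=b$ in $K_{v_0}$. Hence $F\subset E$. As $b\neq1$, case $(*)$ never occurs. As $\beta$ generates $F$, each $\iota_\la$ is the inclusion $F\subset E\subset E_\la$.

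\medskip
{\bf Step 5}. Proof of c) and d).

I) Let $\la$ lie over $v\in S$. The group $\rho_\la(\Pi)$ is open, and it is unbounded by Step 4. The Lie algebra of its compact normal subgroup $\rho_\la(\Pi_0)$ is an ideal in $\Lie\bo H_\la$, which is simple over $\B Q_{\ell_v}$. A compact open subgroup has compact normalizer, so $\rho_\la(\Pi_0)$ is finite. It is then centralized by an open subgroup, hence trivial.

So $\rho_\la$ factors through $G$. Since its image is open and the factors of $G$ are simple, it factors through one $G_{v'}$ and induces an isomorphism $\Lie\bo G_{v'}\to\Lie\bo H_\la$. This isomorphism is semilinear for a continuous isomorphism $\sigma:K_{v'}\to E_\la$. Comparing traces on $\Gm_0$, we see that $\sigma$ is the identity on $F$. Therefore $v'=v$ and $E_\la=F_v$.

II) We have obtained an isomorphism $V_v\cong V_\la$ of sheaves of Lie algebras over $k$. It commutes with Frobenius, because $V_\la$ has no non-trivial automorphism as a sheaf of $E_\la$-Lie algebras. Take $v=v_0$ and compare traces of Frobenius. We find that $\sigma:K_{v_0}\to E_\la$ is the identity on $E$, so $\la=\la_0$. Thus $E$ has a single place over $v_0$, and its local degree is one. Hence $E=F$.

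III) We may now write $w$ for $\la$, and identify $\bo H_w$ with $\bo I_{F_w}$ by $(**)$. For $w\in S$ the homomorphism $\rho_w$ is the projection, by I). For $w\notin S$ the group $\rho_w(\Gm)$ is bounded and the set $\pi\bs\Pi/\Gm$ is finite, so the open group $\rho_w(\Pi)$ is compact. This proves c) and d).

\medskip
{\bf Step 6}. Boundedness of $\Dt$.

I) Fix $w\notin S$ prime to $p$. Call a point $\wt y\in\wt X$ over $y\in M$ {\em good} if $\rho_w$ restricts to the natural inclusion on $\Pi_{\wt y}\cong\Gm_y\subset\bo I(F)$. It is enough to check this on a subgroup of finite index, because such subgroups have trivial centralizer in $\bo I$. The point $\wt x$ is good.

Let $\wt Y_0$ be an irreducible component of the preimage of a component $Y_0$ of $M$, and let $\Pi'\subset\Pi$ be its stabilizer. The kernel of $\Pi'\to\Gm(Y_0)$ is the image of $\pi_1(W^\nu)$, in the notation of Step 1. Its image under $\rho_w$ is finite, by Lemma \ref{L:const}. Only finitely many components over $Z$ pass through a point $\wt y\in\wt Y_0$, so $\Pi'$ contains a subgroup of finite index in $\Pi_{\wt y}$.

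Suppose that $\wt Y_0$ has a good point. Then $\rho_w(\Pi')$ is Zariski dense, so it has no non-trivial finite normal subgroup. Hence $\rho_w|_{\Pi'}$ factors through the image of $\Pi'$ in $\Gm(Y_0)$. On this image it agrees with the inclusion on a subgroup of finite index, and so everywhere. It follows that all points of $\wt Y_0$ are good.

II) Moving along chains, we see that each point of $M$ has a good lift. Given $\delta\in\Dt$, choose a lift $\wt\delta\in\Pi$ for which $\wt\delta\wt x$ is good. Conjugation by $\rho_w(\wt\delta)$ and conjugation by $\delta$ agree on $\Gm$, so $\delta=\rho_w(\wt\delta)$. Thus $\Dt$ lies in the compact group $\rho_w(\Pi)$. This completes the proof of the Main Theorem.\qed

\appendix
\section{On discriminants and independence of $\la$}

Let $B$ be a smooth projective geometrically connected variety over a finite field, and let $E$ be a number field. A {\em system} on $B$ is a family of lisse $E_\la$-sheaves $V_\la$ of rank $m$, pure of weight zero and equipped with non-degenerate symmetric bilinear forms, whose characteristic polynomials of Frobenius have coefficients in $E$ and do not depend on $\la$. An adjoint system is a system.

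\begin{Def}\label{D:loop}
A {\em loop} consists of a smooth connected projective curve $C$ over $k$, a point $c\in C$, morphisms $f_1,f_2:C\to B$ with $f_1(c)=f_2(c)$, and isometries $\theta_\la:f_1^*V_\la\cong f_2^*V_\la$. We require $f_1^*V_\la$ to be absolutely irreducible on every open subgroup of $\pi_1(C)$. The fibre $\theta_{\la,c}$ is an automorphism of a fibre of $V_\la$, and the {\em invariants} of the loop are
$$\beta_\la=(\Tr\theta_{\la,c}/m)^2\in E_\la.$$
The loop is {\em algebraic} if all the $\beta_\la$ are roots of one non-zero polynomial over $E$.
\end{Def}

\begin{Emp}\label{E:prod}
Loops can be multiplied. Given loops for systems on $B$ and $B'$, take the exterior tensor product on $B\times B'$ and a smooth ample curve in $C\times C'$ through $(c,c')$. The invariants of the product are $\beta_\la\beta'_\la$.

For an adjoint system, each point $y\in B(\B F_{q^n})$ gives a loop. Take for $f_1$ the inclusion of a smooth complete intersection curve through $y$, and for $f_2$ its composition with the $q^n$-Frobenius endomorphism of $B$. All the invariants of this loop are equal to $\epsilon_y=(\Tr\Fr_y/m)^2\in E$.
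\end{Emp}

\begin{Thm}\label{T:loop}
For an algebraic loop in an adjoint system, there is a $b\in E$ such that $\beta_\la=b$ for a set of places of density one, and such that for every $\la$ we have $\beta_\la^n=b^n$ for some $n\geq1$.
\end{Thm}

The geometric input is the following statement about arbitrary loops.

\begin{Prop}\label{P:disc}
Fix a loop, a prime $\ell$ and a non-empty open set $O\subset\B Q_\ell$. There is an infinite arithmetic progression $R\subset\B Q\cap O$ such that for each $r\in R$ there is a $c_r\in E^\times$ with
$$r-\beta_\la\in c_rE_\la^{\square}\quad\text{for all }\la.$$
\end{Prop}
\begin{proof}
a) Choose positive integers $a$ and $s$ with $4a/s^2\in O$. Replace $C$ by a cover having $s$ distinct points over $c$. Let $J=C_1\cup C_2$ be the nodal curve obtained by gluing two copies of $C$ at these $s$ points. Map $J$ to $B\times B$ by $(f_1,f_1)$ on $C_1$ and by $(f_1,f_2)$ on $C_2$. For $i=1,2$ choose a map $J\to\B P^1$ which has degree prime to $\ell$ on $C_i$ and is constant on the other component. Choose an elliptic curve $A$ with a geometrically non-trivial rank one sheaf $\chi$ of order two, and map $J$ to a point of $A$. Together with a projective embedding of $J$, these maps embed $J$ in
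$$P=B\times B\times\B P^1\times\B P^1\times A\times\B P^d.$$

Put $\C W_\la=\C Hom(\mathrm{pr}_1^*V_\la,\mathrm{pr}_2^*V_\la)\otimes\chi$. These sheaves form a system on $P$ and are geometrically absolutely irreducible. They have no cohomology, because $\chi$ has none. The space of sections of $\C W_\la$ over $C_i$ is a line. It is spanned by $e_1=\mathrm{id}$ for $i=1$ and by $e_2=\theta_\la$ for $i=2$. We have $(e_i,e_i)=m$, and $(e_1,e_2)=\Tr\theta_{\la,c}$ at each node. Frobenius acts on $e_i$ by a sign, so over a suitable finite field $e_1$ and $e_2$ are invariant for all $\la$.

b) By \cite[Thm.~7]{AK}, we can cut $P$ successively by smooth ample hypersurfaces containing $J$, until we reach a smooth threefold $Y$. Let $H_1$ and $H_2$ be the pull-backs of $\C O(1)$ from the two factors $\B P^1$. Put
$$H=H_0+n_1H_1+n_2H_2,\qquad L=2H-K_Y,$$
where $n_1,n_2\geq0$ and $H_0$ is sufficiently ample. Then a general member of $|L|$ containing $J$ is smooth. Any ten points of $Y\sm J$ impose independent conditions on the sections of $L$ vanishing on $J$, and any ten points of $Y$ impose independent conditions on all sections. We may also assume that the Euler number $e(T)$ of a smooth $T\in|L|$ is at least $8$. It is even by Noether's formula, since $K_T=2H|_T$.

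By the weak Lefschetz theorem and duality, $\C W_\la$ has cohomology only in the middle degree, both on $Y$ and on $T$. So $\C H_\la(T)=H^2(T,\C W_\la(1))$ is a non-degenerate quadratic space of even dimension $m^2e(T)$. By the trace formula, the characteristic polynomial of Frobenius on it has coefficients in $E$ and does not depend on $\la$.

c) Suppose that $T\supset J$. By adjunction $C_i^2=-2a_i$, where $a_i=H\cdot C_i+1-g(C)$. The integer $a_i$ is an affine function of $n_i$ alone, with slope prime to $\ell$. Fix $n_2$ so that $a_2$ is $\ell$-adically close to $1$. Let $n_1$ run over a progression on which $a_1$ is close to $a$. Then $r=4a_1a_2/s^2$ runs over a progression $R\subset O$.

The sections $e_i$ have Frobenius-invariant classes $z_i\in\C H_\la(T)$. Their Gram determinant is
\begin{equation}\label{e:Gram}
\det\begin{pmatrix}-2ma_1&s\Tr\theta_{\la,c}\\ s\Tr\theta_{\la,c}&-2ma_2\end{pmatrix}=m^2s^2(r-\beta_\la).
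\end{equation}
Fix $r$. From now on we consider only those $\la$ with $\beta_\la\neq r$, since for the others there is nothing to prove. Let $\C K_\la(T)$ be the orthogonal complement of $z_1$ and $z_2$. Then $\C H_\la$ is a lisse sheaf on the space of all sections of $L$ with smooth zero locus, and $\C K_\la$ is a lisse sheaf on the space of those which vanish on $J$.

d) We claim that the geometric monodromy group of each of these two sheaves contains the special orthogonal group. Put $J'=\emptyset$ in the first case and $J'=J$ in the second. Embed $E$ in $\B C$, and let $\tau(y)\in\B R$ be the trace of Frobenius on $\C W_\la$ at $y\in Y(\B F_Q)$. For a uniformly random section $\sigma$ of $L$ over $\B F_Q$ vanishing on $J'$, put
$$\xi(\sigma)=\frac1Q\sum_{y\in(Y\sm J')(\B F_Q)}\Bigl(1_{\sigma(y)=0}-\frac1Q\Bigr)\tau(y).$$
By Deligne's estimates \cite{De},
$$\sum_{Y(\B F_Q)}\tau=O(Q^{3/2}),\qquad\sum_{Y(\B F_Q)}\tau^2\sim Q^3,\qquad\sum_{J(\B F_Q)}\tau=2Q+O(Q^{1/2}).$$
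Hence, when the zero locus of $\sigma$ is smooth, the trace of Frobenius on our sheaf at $\sigma$ is $\xi(\sigma)+O(Q^{-1/2})$.

Any ten of the events $\sigma(y)=0$ are independent, each with probability $1/Q$. So $\xi$ has mean $0$, its variance tends to $1$, and its $j$-th cumulant is $O(Q^{2-j})$ for $3\leq j\leq10$. Therefore its eighth moment tends to the Gaussian value $105$, and its tenth moment is bounded. The singular sections have probability $O(1/Q)$, so by H\"older's inequality we may discard them.

By the trace formula and \cite{De}, the eighth moment of the trace differs by $o(1)$ from the trace of Frobenius on the geometric coinvariants of the eighth tensor power. The eigenvalues on this space have absolute value $1$, so its dimension is $105$, as for the full orthogonal group. The monodromy group is reductive, by purity. A reductive subgroup of $O_n$, $n\geq5$, with the same eighth moment as $O_n$ contains $SO_n$, by a theorem of Guralnick and Tiep \cite[Thm.~1.4]{GT}. This proves the claim.

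e) Let $\Phi$ be an isometry of a non-degenerate quadratic space with $\det(\Phi-\Phi^{-1})\neq0$. The form $((\Phi-\Phi^{-1})x,y)$ is alternating and non-degenerate, so its determinant is a square. Hence the determinant of the quadratic space equals $\det(\Phi-\Phi^{-1})$ up to a square (compare \cite{Za}).

Both of our sheaves have even rank. By d) and Chebotarev's theorem, applied for one $\la$, there are smooth members $T$ and $T'\supset J$ over finite fields such that Frobenius has no eigenvalue $\pm1$ on $\C H_\la(T)$ and on $\C K_\la(T')$. The two characteristic polynomials have coefficients in $E$ and do not depend on $\la$. So, up to squares in $E_\la$, the determinants of $\C H_\la(T)$ and $\C K_\la(T')$ are elements of $E^\times$ independent of $\la$. The spaces $\C H_\la(T)$ and $\C H_\la(T')$ are isometric, being fibres of a lisse sheaf of quadratic spaces over a connected base. The assertion now follows from (\ref{e:Gram}).
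\end{proof}

\begin{Lem}\label{L:Kum}
For an algebraic loop in any system, there is a $b\in E$ such that $\beta_\la=b$ for a set of places of density one, and
$$(r-\beta_\la)(r-b)\in E_\la^{\square}\quad\text{for all $\ell$, all }\la\mid\ell\text{ and all }r\in\B Q_\ell.$$
\end{Lem}
\begin{proof}
Fix a non-zero polynomial over $E$ vanishing at all the $\beta_\la$, and let $\alpha\in\overline E$ be one of its roots. Consider the places of $E(\alpha)$ of degree one at which $\alpha=\beta_\la$, where $\la$ is the place below. Call $\alpha$ {\em frequent} if they have positive upper density. Some root is frequent, and the conjugates over $E$ of a frequent root are frequent.

Take any $R$ as in Proposition \ref{P:disc}. If $\alpha$ is frequent, the elements $c_r(r-\alpha)$, $r\in R$, are all squares on one set of places of positive upper density. By Chebotarev's theorem they lie in finitely many square classes of $E(\alpha)$.

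Suppose that $\alpha'\neq\alpha$ is also frequent. Then the products $(r-\alpha)(r-\alpha')$ lie in finitely many square classes of $E(\alpha,\alpha')$. But at almost every place of degree one of this field, $R$ is dense in the ring of integers and $\alpha-\alpha'$ is a unit. So one of the products has valuation $1$ there, a contradiction.

Thus there is a single frequent root $b$. It lies in $E$, and $\beta_\la=b$ on a set of density one. Hence $c_r(r-b)\in E^{\square}$, which gives the last assertion for $r\in R$. The open set $O$ was arbitrary, and $E_\la^{\square}$ is closed. So the assertion holds for all $r\in\B Q_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:loop}]
Take $b$ from Lemma \ref{L:Kum}, and fix $\la\mid\ell$. Let $\Omega\subset E_\la^\times$ be the closed semigroup generated by those $\epsilon_y$ of \ref{E:prod} which are units at $\la$. It is compact, hence a group. By Chebotarev's theorem it contains $(\Tr\Ad h/m)^2$ for all $h$ near $1$ in $\bo H_\la(E_\la)$. This function of $h$ is not constant, so $\Omega$ is open. Let $n$ be the index of $\B Q_\ell^\times\Omega$ in $E_\la^\times$.

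Apply Lemma \ref{L:Kum} to the product of $n$ copies of our loop with finitely many loops attached to points $y$, and pass to the closure. We get
$$(r-\epsilon\beta_\la^n)(r-\epsilon b^n)\in E_\la^{\square}\quad\text{for all }r\in\B Q_\ell\text{ and }\epsilon\in\Omega.$$
So the polynomial $(z-\beta_\la^n)(z-b^n)$ takes only square values on the open set $\B Q_\ell^\times\Omega$. If $\beta_\la^n\neq b^n$, then one of these two numbers is non-zero, and it is a simple root lying in this open set. Near such a root the polynomial takes all sufficiently small values, including non-squares. Hence $\beta_\la^n=b^n$.
\end{proof}

\end{document}
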